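\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The susceptibility, the spectral gap and the LSI at the critical point of spin systems with infinite range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ferromagnetic $\varphi^4$ and Ising systems on $\Z^d$ whose interaction decays like $|i-j|^{-d-\alpha}$, at all temperatures down to and including the critical one. For $\alpha<d/2$ we show that the logarithmic Sobolev constant, the spectral gap and the inverse susceptibility agree up to constant factors in every finite volume. This determines the critical slowing down of these systems. For $\alpha<1$ we show that the three quantities are polynomially equivalent. In particular, the critical Dyson model mixes in polynomial time, also in the range where its critical exponents are not those of mean-field theory. The proofs remove the interaction one length scale at a time. They need neither reflection positivity nor a small parameter.
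\end{abstract}

\section{Introduction}

This article is about the relaxation to equilibrium of ferromagnetic spin systems on $\Z^d$ at and near their critical point. The spins are either real valued, with a quartic single-site potential, or take the values $\pm1$. Two spins at distance $r$ interact with a strength of order $r^{-d-\alpha}$.

Away from the critical point there is a well developed theory, which identifies three properties of the finite volume Gibbs measures. Each is understood uniformly in the volume and the boundary condition.
\begin{enumerate}
\item Correlations decay summably.
\item A logarithmic Sobolev inequality (LSI) holds.
\item A Poincar\'e inequality (PI) holds.
\end{enumerate}
Their equivalence is due to Stroock and Zegarlinski \cite{SZ} for compact spins and finite range, and to Laroche \cite{La} for compact spins and infinite range. For unbounded spins it was proved by Yoshida \cite{Yo} for finite range and by Henderson and Menz \cite{HM} for $\alpha>d$.

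Each of the three properties comes with a number: the inverse $1/\chi$ of the susceptibility, the LSI constant $\varrho$, and the spectral gap $\lambda$. One always has
\[
\varrho\le\lambda\le 1/\chi .
\]
All three numbers tend to zero at the critical point, and the theorems above do not say how their rates compare. This is the problem of critical slowing down. The prediction \cite{HH} is that $\lambda$ is of order $1/\chi$ above the upper critical dimension, which for $\alpha<2$ means $d>2\alpha$ \cite{FMN}. Below that dimension, $\lambda$ should be a power of $1/\chi$.

We recall what is known. Lubetzky and Sly \cite{LS} proved a polynomial bound for the critical planar Ising model, using crossing estimates that are specific to the plane. Sharp or nearly sharp exponents are known on the complete graph \cite{DLP} and for certain hierarchical models \cite{BB}. The general result closest to ours is due to Bauerschmidt and Dagallier \cite{BD1,BD2}. Building on a correlation inequality of Ding, Song and Sun \cite{DSS}, they showed for Ising ferromagnets that
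\begin{equation}\label{e_BD}
\frac1{\varrho(\beta)}\le C+C\int_0^\beta\exp\Big(C\int_0^t\chi(s)\,ds\Big)dt .
\end{equation}
If $\chi(\beta)\le D/(\beta_c-\beta)$, this bound is polynomial. Its exponent depends on $D$ and, as they point out, is not the expected one on $\Z^d$. If $\chi$ diverges like a higher power, then \eqref{e_BD} is only a stretched exponential.

Our first main result, Theorem~\ref{t_sharp}, proves the prediction for all $\alpha<d/2$. It gives $\varrho\ge c/\chi$ in every finite volume, with every boundary condition and external field, and at every $\beta\le\beta_c$. So the equivalence of (1)--(3) extends to the critical point as an equivalence of the three constants. In particular, the uniform LSI constant and the uniform spectral gap are both of order $\beta_c-\beta$.

Our second main result, Theorem~\ref{t_poly}, goes below the upper critical dimension. It gives $\varrho\ge c\chi^{-p}$ for all $\alpha<1$. For $d=1$ this covers the whole range $0<\alpha<1$ of Dyson's model \cite{Dy}. For $1/2<\alpha<1$ the susceptibility is predicted to diverge faster than in mean-field theory, and Slade \cite{Sl} proved this in a perturbative regime. To our knowledge, Theorem~\ref{t_poly} is the first polynomial bound at a non-classical critical point of a translation invariant lattice model that is not planar.

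Both results come from one observation. The bound \eqref{e_BD} is obtained by lowering all couplings at the same rate, and every step of that procedure loses a factor caused by fluctuations at the lattice scale. If the interaction has infinite range, one can lower the longest couplings first. The loss is then governed by fluctuations at the scale of those couplings. It is summable over the scales when $\alpha<d/2$, and bounded on each scale when $\alpha<1$.

The static estimates needed for this are proved here as well (Theorem~\ref{t_static}). For reflection positive interactions, estimates of this kind follow from infrared bounds \cite{AF}, and for sufficiently spread-out interactions from the lace expansion \cite{CS}. We assume neither. The idea of studying a critical long-range model by cutting off its long edges comes from Hutchcroft's work on percolation \cite{Hu1,Hu2}, where analogues of several of our static estimates are proved.

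\section{Main Results}

\subsection{Setting}

We write $|i|$ for the $\ell^\infty$ norm on $\Z^d$ and set $B_r=\{i:|i|\le r\}$. The single-site measure $\nu$ is one of the following:
\begin{itemize}
\item ($\varphi^4$ spins) $\nu(dt)=\exp(-\frac{g}{4!}t^4-\frac b2t^2)\,dt$, with $g>0$ and $b\in\R$;
\item (Ising spins) $\nu=\delta_{1}+\delta_{-1}$. In this case we set $g=2$.
\end{itemize}
Given a finite nonempty set $\Lambda\subset\Z^d$, a symmetric matrix $A$ and a field $h\in\R^\Lambda$, let
\begin{equation}\label{e_gibbs}
\mu^h_{\Lambda,A}(dx)=\frac1Z\exp\Big(\frac12\sum_{i,j\in\Lambda}A_{ij}x_ix_j+\sum_{i\in\Lambda}h_ix_i\Big)\prod_{i\in\Lambda}\nu(dx_i).
\end{equation}
A boundary condition only changes $h$, so it needs no separate notation. We call $A$ \emph{ferromagnetic} if $A_{ij}\ge0$ for $i\ne j$. The diagonal of $A$ is unrestricted.

A \emph{kernel} is an even summable function $K:\Z^d\to\R$. We identify it with the matrix $K(i-j)$ and write $|K|_p$ for its $\ell^p$ norms. The system of interest has the kernel $\beta J$, where $\beta\ge0$, $J(0)=0$, and, for some $\alpha>0$,
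\begin{equation}\label{e_lower}
J(i)\ge c_J|i|^{-d-\alpha}\qquad(i\ne0).
\end{equation}
For some statements we also assume
\begin{equation}\label{e_upper}
J(i)\le C_J|i|^{-d-\alpha}\qquad(i\ne0).
\end{equation}

Let $\nabla_if$ be the partial derivative in the $\varphi^4$ case, and $\frac12(f|_{x_i=1}-f|_{x_i=-1})$ in the Ising case. The spectral gap $\lambda(\mu)$ and the LSI constant $\varrho(\mu)$ are the largest constants such that
\[
\lambda\var_\mu(f)\le\int|\nabla f|^2d\mu,\qquad \varrho\Ent_\mu(f^2)\le2\int|\nabla f|^2d\mu
\]
for all $f$. Here $\Ent_\mu(F)=\mu(F\log F)-\mu(F)\log\mu(F)$. For the measure $\mu^h_{\Lambda,\beta J}$ we denote these constants by $\lambda^h_\Lambda(\beta)$ and $\varrho^h_\Lambda(\beta)$.

For ferromagnetic $A$ let $G_{\Lambda,A}(i,j)=\int x_ix_j\,d\mu^0_{\Lambda,A}$. The \emph{susceptibility} $\chi_\Lambda(A)$ is the largest eigenvalue of this matrix. For a ferromagnetic kernel $K$ we put
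\[
G_K(i)=\sup_\Lambda G_{\Lambda,K}(0,i),\qquad \chi(K)=\sum_iG_K(i)\in(0,\infty].
\]
The Griffiths inequality gives $\chi(K)=\sup_\Lambda\chi_\Lambda(K)$. Indeed, $\chi(K)$ bounds the row sums of $G_{\Lambda,K}$, and for the other direction one tests with constant vectors on large cubes. The critical point is
\[
\beta_c=\sup\{\beta:\chi(\beta J)<\infty\}.
\]
Linearizing the LSI and testing the PI with linear functions gives
\begin{equation}\label{e_easy}
\varrho_\Lambda^0(\beta)\le\lambda_\Lambda^0(\beta)\le1/\chi_\Lambda(\beta J).
\end{equation}

\begin{rem}[Notation]
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that depends only on $d$, $\alpha$, $J$ and $\nu$. We write $a\asymp b$ if both $a\lesssim b$ and $b\lesssim a$. Constants named $c$, $C$ or $p$ have the same dependence.
\end{rem}

\subsection{Main Results}

The first theorem reverses both inequalities in \eqref{e_easy}.

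\begin{thm}\label{t_sharp}
Assume \eqref{e_lower} with $\alpha<d/2$. Then for all $\beta\le\beta_c$, all finite $\Lambda$ and all $h\in\R^\Lambda$,
\[
\varrho^h_\Lambda(\beta)\gtrsim\frac1{\chi_\Lambda(\beta J)} .
\]
In particular, $\varrho^0_\Lambda(\beta)\asymp\lambda^0_\Lambda(\beta)\asymp1/\chi_\Lambda(\beta J)$.
\end{thm}

Apart from summability, no upper bound on $J$ is required here, and the shape of $\Lambda$ is arbitrary. The second theorem is of interest for $d=1$ and $1/2\le\alpha<1$, where the first one does not apply.

\begin{thm}\label{t_poly}
Assume \eqref{e_lower} and \eqref{e_upper} with $\alpha<1$. There is $p<\infty$ such that for all $\beta\le\beta_c$, all finite $\Lambda$ and all $h\in\R^\Lambda$,
\[
\varrho^h_\Lambda(\beta)\gtrsim\chi_\Lambda(\beta J)^{-p}.
\]
\end{thm}

These two theorems reduce the dynamics to the susceptibility, which the next result estimates.

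\begin{thm}\label{t_static}
Assume \eqref{e_lower} with $\alpha<d$.
\begin{enumerate}
\item[(a)] We have $0<\beta_c<\infty$ and $\chi_\Lambda(\beta_cJ)\lesssim(1+\diam\Lambda)^\alpha$.
\item[(b)] If $\alpha<d/2$, then $G_{\beta_cJ}\in\ell^2(\Z^d)$ and $\chi(\beta J)\asymp(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$.
\item[(c)] If $\alpha<1$ and \eqref{e_upper} holds, then $\chi_{B_L}(\beta_cJ)\asymp L^\alpha$ for $L\ge1$, and $G_{\beta_cJ}(i)\lesssim(1+|i|)^{\alpha-d}$.
\end{enumerate}
\end{thm}

Together with \eqref{e_easy}, the three theorems have the following immediate consequences.

\begin{cor}\label{c_main}
Assume \eqref{e_lower}.
\begin{enumerate}
\item If $\alpha<d/2$, then for $\beta<\beta_c$,
\[
\inf_{\Lambda,h}\varrho^h_\Lambda(\beta)\asymp\inf_{\Lambda,h}\lambda^h_\Lambda(\beta)\asymp\beta_c-\beta .
\]
At the critical point, $\varrho^h_{B_L}(\beta_c)\gtrsim L^{-\alpha}$ for all $h$.
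\item If $\alpha<\min(1,d/2)$ and \eqref{e_upper} holds, then $\varrho^0_{B_L}(\beta_c)\asymp\lambda^0_{B_L}(\beta_c)\asymp L^{-\alpha}$. That is, the dynamical critical exponent equals $\alpha$.
\item If $\alpha<1$ and \eqref{e_upper} holds, then $\varrho^h_{B_L}(\beta_c)\gtrsim L^{-p\alpha}$ for all $h$, and $\lambda^0_{B_L}(\beta_c)\lesssim L^{-\alpha}$.
\end{enumerate}
\end{cor}

\begin{rem}[Mixing times]
Consider Ising spins in a bounded field, with any boundary condition. The Dirichlet form of the heat-bath dynamics with rate one per site is then comparable to ours. The standard bound of the mixing time by the LSI constant \cite{DS} shows that the critical dynamics on $B_L$ mixes in time $O(L^\alpha\log L)$ in case (1), and in time $O(L^{p\alpha}\log L)$ in case (3).
\end{rem}

\begin{rem}[What is not covered]
We do not treat finite range or non-ferromagnetic interactions, and the exponent $p$ is not optimal. We also have no result when $\alpha\ge\max(1,d/2)$. The proof of Theorem~\ref{t_poly} uses $\alpha<1$ only in the static Lemma~\ref{l_trunc}, so it gives a polynomial bound whenever \eqref{e_upper} and the conclusion of that lemma hold. We expect this to be the case throughout the long-range regime predicted by Sak \cite{Sak}.
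\end{rem}

\paragraph{Outline of article:}
Section~\ref{s_remove} collects the correlation inequalities we use and bounds the effect on the LSI constant of removing a part of the interaction. Section~\ref{s_sharp} proves Theorem~\ref{t_sharp} and Theorem~\ref{t_static}(b). Section~\ref{s_poly} proves Theorem~\ref{t_static}(a), Theorem~\ref{t_poly} and Theorem~\ref{t_static}(c). The bound $\beta_c<\infty$ is used in Section~\ref{s_sharp}, but its proof in Lemma~\ref{l_dyson} depends only on Lemma~\ref{l_known}.

\section{Removing a part of the interaction}\label{s_remove}

\subsection{Correlation inequalities}

The next lemma lists the published results on which we rely.

\begin{lem}\label{l_known}
Let $A$ be ferromagnetic and write $G_\Lambda=G_{\Lambda,A}$.
\begin{enumerate}
\item[(i)] (Griffiths, see \cite{FFS}.) $G_\Lambda(i,j)$ is nonnegative. It is nondecreasing in $\Lambda$ and in every entry of $A$, including the diagonal entries.
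\item[(ii)] (Lebowitz \cite{Le}; Aizenman \cite{Ai}; Brydges, Fr\"ohlich and Sokal \cite{BFS}.) The fourth joint cumulant $U$ of the spins under $\mu^0_{\Lambda,A}$ satisfies
\[
0\le-U(i,j,k,l)\le g\sum_{u\in\Lambda}G_\Lambda(i,u)G_\Lambda(j,u)G_\Lambda(k,u)G_\Lambda(l,u).
\]
\item[(iii)] (Simon \cite{Si}; Lieb \cite{Li}.) Let $i\in S\subset\Lambda$ and $j\in\Lambda$, and set $G_S(i,j)=0$ if $j\notin S$. Then
\[
G_\Lambda(i,j)\le G_S(i,j)+\sum_{k\in S,\ l\in\Lambda\setminus S}G_S(i,k)A_{kl}G_\Lambda(l,j).
\]
\item[(iv)] (FKG, see \cite{FFS}; Ding, Song and Sun \cite[Corollary 1.3 and Remark 1.5]{DSS}.) For every $h\in\R^\Lambda$,
\[
0\le\cov_{\mu^h_{\Lambda,A}}(x_i,x_j)\le G_\Lambda(i,j).
\]
\end{enumerate}
\end{lem}

Inequality (iii) is usually stated for Ising spins and $j\notin S$. For $j\in S$, attach a new spin to $j$ with coupling $\eps$, apply the inequality to the new spin, divide by $\tanh\eps$ and let $\eps\to0$. The $\varphi^4$ case follows by the Ising approximation of Simon and Griffiths \cite{SG}. Inequality (iv) has recently been extended to further single-site potentials in \cite{ABBD}.

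We record two consequences. Comparing with a single site, (i) gives
\begin{equation}\label{e_chi_lower}
\chi_\Lambda(K)\gtrsim1\qquad\text{whenever }|K(0)|\lesssim1 .
\end{equation}
By (iv) and the Perron--Frobenius theorem, the covariance matrix of $\mu^h_{\Lambda,K}$ has norm at most $\chi_\Lambda(K)$, for every $h$.

\subsection{The cost of a removal}

Define
\[
R_\Lambda(K)=\sup_{h\in\R^\Lambda}\ 1/\varrho(\mu^h_{\Lambda,K}).
\]
The following lemma is the conservation of entropy under stochastic localization due to Chen and Eldan \cite{CE}, combined with Lemma~\ref{l_known}(iv) as in \cite{BD1}. We include the proof because the exact constant in the exponent matters for us.

\begin{lem}\label{l_remove}
Let $K$ and $K-\kappa$ be ferromagnetic kernels, with $\kappa$ positive semidefinite. Then
\[
R_\Lambda(K)\le\exp\Big(|\kappa|_1\int_0^1\chi_\Lambda(K-t\kappa)\,dt\Big)\,R_\Lambda(K-\kappa).
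\]
\end{lem}

\begin{proof}
Let $Q$ be the square root of the matrix $(\kappa(i-j))_{i,j\in\Lambda}$, so that $\|Q\|^2\le|\kappa|_1$. Let $X$ have law $\mu=\mu^h_{\Lambda,K}$, and put $Y_t=tQX+W_t$ for an independent Brownian motion $W$ in $\R^\Lambda$. By Bayes' formula, the law of $X$ given $(Y_s)_{s\le t}$ is
\[
\mu_t=\mu^{h+QY_t}_{\Lambda,K-t\kappa}.
\]

It suffices to consider smooth $f$ with bounded gradient and with values in a compact subset of $(0,\infty)$. The martingale $F_t=\mu_t(f^2)$ satisfies the filtering equation
\[
dF_t=Qa_t\cdot d\widetilde W_t,\qquad a_t=\cov_{\mu_t}(f^2,x)\in\R^\Lambda,
\]
where $\widetilde W_t=Y_t-\int_0^tQ\mu_s(x)\,ds$ is a Brownian motion. Put
\[
e(t)=\E\Ent_{\mu_t}(f^2)=\mu(f^2\log f^2)-\E[F_t\log F_t].
\]
By It\^o's formula, $e'(t)=-\frac12\E[|Qa_t|^2/F_t]$.

Let $\gamma_t=\chi_\Lambda(K-t\kappa)$. Every exponential tilt of $\mu_t$ has a covariance matrix of norm at most $\gamma_t$. Hence $\log\mu_t(e^{v\cdot(x-\mu_t(x))})\le\gamma_t|v|^2/2$ for all $v$. The entropy inequality then gives
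\[
\frac{v\cdot a_t}{F_t}\le\frac{\Ent_{\mu_t}(f^2)}{F_t}+\frac{\gamma_t|v|^2}2 .
\]
Optimizing in $v$ yields $|a_t|^2\le2\gamma_tF_t\Ent_{\mu_t}(f^2)$. Therefore $e'(t)\ge-|\kappa|_1\gamma_te(t)$, and
\[
e(0)\le\exp\Big(|\kappa|_1\int_0^1\gamma_t\,dt\Big)e(1).
\]
Finally, $e(0)=\Ent_\mu(f^2)$, and since $\E\mu_1=\mu$,
\[
e(1)\le2R_\Lambda(K-\kappa)\,\E\int|\nabla f|^2d\mu_1=2R_\Lambda(K-\kappa)\int|\nabla f|^2d\mu.\qedhere
\]
\end{proof}

A kernel that is not positive semidefinite can be removed at twice the cost. Below, $\delta_0$ denotes the indicator function of the origin.

\begin{cor}\label{c_remove}
Let $K$ be a ferromagnetic kernel.
\begin{enumerate}
\item[(a)] Let $\kappa\ge0$ be a kernel with $\kappa(0)=0$ such that $K-\kappa$ is ferromagnetic. Then
\[
R_\Lambda(K)\le e^{2|\kappa|_1\chi_\Lambda(K)}R_\Lambda(K-\kappa-|\kappa|_1\delta_0).
\]
\item[(b)] If $|K|_1\lesssim1$ and $\chi_\Lambda(K)\lesssim1$, then $R_\Lambda(K)\lesssim1$.
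\end{enumerate}
\end{cor}

\begin{proof}
The kernel $\kappa+|\kappa|_1\delta_0$ is diagonally dominant, hence positive semidefinite. It is also nonnegative, so removing it lowers $\chi_\Lambda$. Now (a) follows from Lemma~\ref{l_remove}.

For (b), apply (a) to the whole off-diagonal part of $K$. What remains is a product measure, so it suffices to bound the LSI constant of one site uniformly in the field. For Ising spins this constant is at least $1$, by the two-point LSI \cite{DS}. For $\varphi^4$ spins the single-site potential is the sum of a uniformly convex function, a linear function and a uniformly bounded function. The criteria of Bakry--\'Emery and Holley--Stroock then apply (see \cite{Led}).
\end{proof}

\subsection{The change of the susceptibility}

We next compare the exponent in Lemma~\ref{l_remove} with the actual change of the susceptibility.

\begin{lem}\label{l_riccati}
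Let $K$ be a ferromagnetic kernel and let $\kappa\ge0$ be a kernel. For $s\ge0$ put $G_s=G_{K+s\kappa}$ and $m(s)=1/\chi(K+s\kappa)$, with $1/\infty=0$. Then $m$ is nonincreasing and Lipschitz with constant $|\kappa|_1$. For almost every $s$ with $m(s)>0$,
\begin{equation}\label{e_riccati}
-m'(s)\ \ge\ |\kappa|_1-\frac g2\langle G_s,\kappa*G_s\rangle\ \ge\ |\kappa|_1-\frac{g|\kappa|_\infty}{2m(s)^2}.
\end{equation}
If $m(1)>0$, then also
\begin{equation}\label{e_increment}
0\le G_1-G_0\le G_1*\kappa*G_1 .
\end{equation}
\end{lem}

\begin{proof}
Fix $\Lambda$ and write $G=G_{\Lambda,K+s\kappa}$. Differentiating \eqref{e_gibbs} gives
\begin{equation}\label{e_derivative}
\partial_sG(i,j)=(G\kappa G)(i,j)+\frac12\sum_{k,l\in\Lambda}\kappa(k-l)U(i,j,k,l).
\end{equation}
By Lemma~\ref{l_known}(i) and (ii), we have $0\le\partial_sG\le G\kappa G$ entrywise. Integrating in $s$ and letting $\Lambda\uparrow\Z^d$ gives \eqref{e_increment}.

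Testing the same inequality with a nonnegative top eigenvector of $G$ gives $0\le\partial_s\chi_\Lambda\le|\kappa|_1\chi_\Lambda^2$ almost everywhere. So $1/\chi_\Lambda$ is nonincreasing and Lipschitz with constant $|\kappa|_1$. The same then holds for $m=\inf_\Lambda1/\chi_\Lambda$.

Now let $s<t$ with $m(t)>0$, and write $\chi_r=1/m(r)$. Insert the lower bound on $U$ into \eqref{e_derivative}, set $i=0$, integrate over $[s,t]$ and sum over $j$. As $\Lambda\uparrow\Z^d$, each term converges monotonically to a finite limit. We obtain
\[
\chi_t-\chi_s\ge\int_s^t\chi_r^2\Big(|\kappa|_1-\frac g2\langle G_r,\kappa*G_r\rangle\Big)dr .
\]
This is the first inequality in \eqref{e_riccati}. The second follows from $\langle G_r,\kappa*G_r\rangle\le|\kappa|_\infty\chi_r^2$.
\end{proof}

In particular, $\beta\mapsto1/\chi(\beta J)$ is Lipschitz, and it is positive at $\beta=0$. Hence $\beta_c>0$. Since $\beta_c$ is finite by Lemma~\ref{l_dyson} below, we also get
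\begin{equation}\label{e_mf_lower}
\chi(\beta_cJ)=\infty,\qquad 1/\chi(\beta J)\le|J|_1(\beta_c-\beta)\quad\text{for }\beta\le\beta_c.
\end{equation}

\section{Proof of Theorem~\ref{t_sharp}: The susceptibility determines the LSI constant}\label{s_sharp}

\subsection{The idea of the proof}

Suppose that the term containing $g$ were absent from \eqref{e_riccati}, as it is for a Gaussian system. Then $\partial_s\log\chi=|\kappa|_1\chi$, so the factor in Lemma~\ref{l_remove} would be at most $\chi(K)/\chi(K-\kappa)$. These factors telescope, and removing the whole interaction would cost $\chi$.

If one removes a multiple of $J$, as in \cite{BD1}, the term containing $g$ is a non-vanishing fraction of the main term. This is why the exponent in \eqref{e_BD} is too large. If instead $\kappa$ is spread evenly over distances up to $L$, that fraction is at most of order $L^{-d}\chi^2$. Such a kernel is available inside $J$ with total mass of order $L^{-\alpha}$, and we will use it when $\chi\lesssim L^\alpha$. The relative error is then $L^{2\alpha-d}$, which is summable over dyadic scales.

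\subsection{The decomposition into scales}

If $\beta<\beta_c/2$, then $\chi(\beta J)\le\chi(\beta_cJ/2)<\infty$, and the theorem follows from Corollary~\ref{c_remove}(b) and \eqref{e_chi_lower}. So let $\beta\in[\beta_c/2,\beta_c]$.

For $n\ge1$ let $u_n$ be the uniform probability distribution on $\{1,\dots,2^n\}^d$, and put
\[
k_n(i)=\sum_ju_n(j)u_n(j+i).
\]
This kernel is nonnegative and positive semidefinite. It vanishes for $|i|\ge2^n$, and it satisfies $|k_n|_1=1$ and $|k_n|_\infty=k_n(0)=2^{-nd}$. Define
\[
\eps_n=\tfrac14\beta_cc_J2^{-n\alpha},\qquad\kappa_n=\eps_nk_n,\qquad K_n=\beta J-\sum_{l\ge n}\kappa_l .
\]
For $i\ne0$, \eqref{e_lower} gives
\[
\sum_{l\ge1}\kappa_l(i)\le\tfrac14\beta_cc_J\sum_{l:\,2^l>|i|}2^{-l(d+\alpha)}\le\tfrac12\beta_cc_J|i|^{-d-\alpha}\le\beta J(i).
\]
So every $K_n$ is ferromagnetic. Moreover $K_{n+1}=K_n+\kappa_n$, $K_n\le\beta J$ and $|K_n|_1\lesssim1$.

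Since $\alpha<d/2$, we can fix $n_0$, independent of $\beta$, such that
\begin{equation}\label{e_n0}
\theta_n:=\sqrt g\,2^{-nd/2}\le\eps_{n+1}/2\qquad\text{for all }n\ge n_0 .
\end{equation}

The main point is that removing the scales above $2^n$ takes the system a definite distance away from criticality.

\begin{lem}\label{l_apriori}
For $n\ge n_0$ we have $\chi(K_n)\le2/\eps_n$.
\end{lem}

\begin{proof}
Write $m_n=1/\chi(K_n)$. By Lemma~\ref{l_riccati}, $m_n$ is continuous in $\beta$, so we may assume $\beta<\beta_c$. Then $m_n\ge1/\chi(\beta J)>0$ for all $n$.

Suppose that $m_n\le\eps_n/2$ for some $n\ge n_0$. We claim that $m_{n+1}\le\theta_n$. If not, then $m(s)=1/\chi(K_n+s\kappa_n)$ exceeds $\theta_n$ on all of $[0,1]$, and \eqref{e_riccati} gives
\[
-m'(s)\ge\eps_n\Big(1-\frac{g\,2^{-nd}}{2\theta_n^2}\Big)=\frac{\eps_n}2 .
\]
Integrating, we find $m_{n+1}\le m_n-\eps_n/2\le0$, which is impossible.

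By \eqref{e_n0}, the claim gives $m_{n+1}\le\eps_{n+1}/2$. By induction, $m_l\le\eps_l/2$ for all $l\ge n$. This contradicts $m_l\ge1/\chi(\beta J)>0$.
\end{proof}

\begin{lem}\label{l_onescale}
For $n\ge n_0$ and every finite $\Lambda$,
\[
R_\Lambda(K_{n+1})\le\exp\big(C2^{-n(d-2\alpha)}\big)\,\frac{\chi(K_{n+1})}{\chi(K_n)}\,R_\Lambda(K_n).
\]
\end{lem}

\begin{proof}
For $s\in[0,1]$ let $\chi_s=\chi(K_n+s\kappa_n)$. Lemma~\ref{l_apriori} gives $\chi_s\le2/\eps_{n+1}$. Multiplying \eqref{e_riccati} by $\chi_s$, we get for almost every $s$ that
\[
\partial_s\log\chi_s\ge\eps_n\chi_s-\tfrac g2\eps_n2^{-nd}\chi_s^3\ge\eps_n\chi_s-C2^{-n(d-2\alpha)}.
\]
Hence
\[
|\kappa_n|_1\int_0^1\chi_s\,ds\le\log\frac{\chi(K_{n+1})}{\chi(K_n)}+C2^{-n(d-2\alpha)}.
\]
Now apply Lemma~\ref{l_remove} and use $\chi_\Lambda\le\chi$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t_sharp}}

Fix $\Lambda$ and abbreviate $\chi_\Lambda=\chi_\Lambda(\beta J)$. Let $N$ be the smallest integer $N\ge n_0$ with $\eps_N\chi_\Lambda\le1$. Then
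\begin{equation}\label{e_N}
1/\eps_N\lesssim\chi_\Lambda .
\end{equation}
This follows from \eqref{e_chi_lower} if $N=n_0$, and from the minimality of $N$ otherwise. We remove the interaction in three steps.

First, the kernel $\sum_{l\ge N}\kappa_l$ is nonnegative and positive semidefinite, and its $\ell^1$ norm is $\lesssim\eps_N$. While it is being removed, the susceptibility in $\Lambda$ stays below $\chi_\Lambda\le1/\eps_N$. Lemma~\ref{l_remove} therefore gives
\[
R_\Lambda(\beta J)\lesssim R_\Lambda(K_N).
\]

Second, we apply Lemma~\ref{l_onescale} for $n=N-1,\dots,n_0$. The error terms are summable because $d>2\alpha$, so
\[
R_\Lambda(K_N)\lesssim\frac{\chi(K_N)}{\chi(K_{n_0})}R_\Lambda(K_{n_0}).
\]

Third, $\chi(K_{n_0})\asymp1$ by Lemma~\ref{l_apriori} and \eqref{e_chi_lower}. Corollary~\ref{c_remove}(b) then gives $R_\Lambda(K_{n_0})\lesssim1$.

Combining the three steps with Lemma~\ref{l_apriori} and \eqref{e_N}, we obtain
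\[
R_\Lambda(\beta J)\lesssim\chi(K_N)\le2/\eps_N\lesssim\chi_\Lambda .
\]
This proves Theorem~\ref{t_sharp}.\qed

\subsection{Proof of Theorem~\ref{t_static}(b)}

Take $\beta=\beta_c$ in the definition of $K_n$. For $n\ge n_0$, \eqref{e_increment}, Young's inequality and Lemma~\ref{l_apriori} give
\[
|G_{K_{n+1}}-G_{K_n}|_2\le\chi(K_{n+1})^2|\kappa_n|_2\lesssim\eps_n^{-1}2^{-nd/2}\lesssim2^{-n(d/2-\alpha)}.
\]
The right side is summable, and $G_{K_{n_0}}\in\ell^1$. Moreover $G_{K_n}$ increases pointwise to $G_c:=G_{\beta_cJ}$, because this is true in each finite volume and suprema commute. Hence $G_c\in\ell^2$.

It follows that
\[
\langle G_c,k_n*G_c\rangle=|u_n*G_c|_2^2\to0\qquad\text{as }n\to\infty.
\]
Indeed, this convergence holds for finitely supported functions in place of $G_c$, and convolution with $u_n$ is a contraction on $\ell^2$. Fix $n\ge1$ with $\frac g2\langle G_c,k_n*G_c\rangle\le\frac14$. By \eqref{e_lower} there is $c>0$ such that
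\[
\kappa:=c\,(k_n-k_n(0)\delta_0)\le J.
\]
Note that $|\kappa|_1\ge c/2$.

Let $\beta<\beta_c$ and $0\le s<\beta_c-\beta$. Then $\beta J+s\kappa\le(\beta+s)J$. So $m(s)=1/\chi(\beta J+s\kappa)$ is positive, and $G_{\beta J+s\kappa}\le G_c$. The first inequality in \eqref{e_riccati} gives $-m'\ge c/2-c/4$. Integrating in $s$, we obtain
\[
1/\chi(\beta J)\ge c(\beta_c-\beta)/4.
\]
The opposite bound is \eqref{e_mf_lower}.\qed

\section{Proof of Theorem~\ref{t_poly}: A polynomial LSI below the upper critical dimension}\label{s_poly}

For $\alpha\ge d/2$ the error in \eqref{e_riccati} is no longer small. A polynomial bound, however, only requires that each dyadic scale cost a bounded factor. For this we need a substitute for Lemma~\ref{l_apriori}, which has two ingredients.

The first is that the susceptibility of a critical cube of side $N$ is at most of order $N^\alpha$. The second is that, for an interaction of finite range, the susceptibility of a cube grows at least linearly in $N$ below the correlation length. For $\alpha<1$ these two facts force the correlation length of the truncated system to be comparable to its range.

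\subsection{The susceptibility of a cube}

Let $v_L(\beta)$ be the variance of $\sum_{i\in Q}x_i$ under $\mu^0_{Q,\beta J}$, where $Q=\{1,\dots,L\}^d$. The next lemma is a doubling argument in the spirit of Dyson \cite{Dy}.

\begin{lem}\label{l_dyson}
Assume \eqref{e_lower} with $\alpha<d$. If $\chi(\beta J)<\infty$, then $\beta v_L(\beta)\lesssim L^{d+\alpha}$ for all $L\ge1$. In particular, $\beta_c<\infty$.
\end{lem}

\begin{proof}
Fix $\delta>0$ with $4^d(1-2\delta)\ge2^{d+\alpha}$, and put $t_L=\beta c_J(2L)^{-d-\alpha}$. Suppose that for some $L$,
\begin{equation}\label{e_large}
t_Lv_L\ge\delta^{-1}\log(18/\delta^4).
\end{equation}

Let $M$ and $M'$ be independent copies of the total spin under $\mu^0_{Q,\beta J}$. Lemma~\ref{l_known}(ii) gives $\E M^4\le3v_L^2$. By the Paley--Zygmund inequality, $M^2\ge(1-\delta)v_L$ with probability at least $\delta^2/3$. By symmetry, $MM'\ge(1-\delta)v_L$ with probability at least $\delta^4/18$.

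The function $F(t)=\log\E e^{tMM'}$ is convex and vanishes at $0$. Using \eqref{e_large}, we get
\[
F'(t_L)\ge\frac{F(t_L)}{t_L}\ge(1-\delta)v_L-\frac{\log(18/\delta^4)}{t_L}\ge(1-2\delta)v_L .
\]

Split a cube of side $2L$ into $2^d$ cubes of side $L$, and fix two of them. Every coupling between these two cubes is at least $t_L$. Lower these couplings to $t_L$, and delete all other couplings that join different cubes. By the Griffiths inequality, the covariance of the two total spins in the original system is at least $F'(t_L)$. Likewise, the variance of each total spin is at least $v_L$. Therefore
\[
v_{2L}\ge4^d(1-2\delta)v_L\ge2^{d+\alpha}v_L .
\]

So \eqref{e_large} also holds for $2L$, and by induction $v_{2^nL}\ge2^{n(d+\alpha)}v_L$ for all $n$. But $v_N\le N^d\chi(\beta J)$ for all $N$, which is a contradiction. Thus \eqref{e_large} fails for every $L$, and this is the first claim. The second follows by taking $L=1$, since $v_1>0$ does not depend on $\beta$.
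\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_static}(a)]
We have already shown $0<\beta_c<\infty$. By continuity in $\beta$, Lemma~\ref{l_dyson} gives $v_L(\beta_c)\lesssim L^{d+\alpha}$. Put
\[
S(r)=\sum_{j\in B_r}G_{B_r,\beta_cJ}(0,j).
\]
For $i\in B_r$ we have $i+B_r\subset B_{2r}$. The Griffiths inequality therefore gives
\begin{equation}\label{e_S_v}
|B_r|\,S(r)\le v_{4r+1}(\beta_c)\le|B_{2r}|\,\chi_{B_{2r}}(\beta_cJ).
\end{equation}
In particular,
\begin{equation}\label{e_S}
S(r)\lesssim r^\alpha\qquad(r\ge1).
\end{equation}
If $\diam\Lambda\le r$, every row sum of $G_{\Lambda,\beta_cJ}$ is at most $S(r)$. Hence $\chi_\Lambda(\beta_cJ)\le S(r)$.
\end{proof}

\subsection{The truncated interaction}

For the rest of the article we assume \eqref{e_lower} and \eqref{e_upper} with $\alpha<1$. For a kernel $0\le K\le\beta_cJ$, consider the finite-size quantity of \cite{Si,Li,DT},
\[
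\Phi_r(K)=\sum_{k\in B_r,\ l\notin B_r}G_{B_r,K}(0,k)K(l-k).
\]
We use two facts about it. The first is
\begin{equation}\label{e_criterion}
\Phi_r(K)<1\quad\Longrightarrow\quad\chi(K)\le\frac{S(r)}{1-\Phi_r(K)} .
\end{equation}
To see this, let $\bar\chi$ be the largest row sum of $G_{\Lambda,K}$, and let $i$ be a row that attains it. Apply Lemma~\ref{l_known}(iii) to the set $(i+B_r)\cap\Lambda$ and sum over $j$. This gives $\bar\chi\le S(r)+\Phi_r(K)\bar\chi$. Since $\bar\chi$ is finite and $\Lambda$ is arbitrary, \eqref{e_criterion} follows.

The second fact comes from averaging over the radius. For given $k$ and $l$, at most $\min(|l-k|,N)$ radii $r\in\{1,\dots,N\}$ satisfy $|k|\le r<|l|$. For these radii, $G_{B_r,K}\le G_{B_N,\beta_cJ}$. Hence
\begin{equation}\label{e_average}
\sum_{r=1}^N\Phi_r(K)\le S(N)\sum_i\min(|i|,N)K(i).
\end{equation}

Let $J_L$ be the kernel that agrees with $J$ on $B_L$ and vanishes elsewhere.

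\begin{lem}\label{l_trunc}
For $L\ge1$ we have $\chi(\beta_cJ_L)\lesssim L^\alpha$.
\end{lem}

\begin{proof}
By \eqref{e_upper} and $\alpha<1$, we have $\sum_i|i|J_L(i)\lesssim L^{1-\alpha}$. So \eqref{e_average} and \eqref{e_S} give
\[
\min_{1\le r\le N}\Phi_r(\beta_cJ_L)\lesssim(L/N)^{1-\alpha}.
\]
Choosing $N$ to be a large multiple of $L$, we find a radius $r$ with
\begin{equation}\label{e_radius}
r\lesssim L,\qquad\Phi_r(\beta_cJ_L)\le\tfrac12 .
\end{equation}
Now \eqref{e_criterion} and \eqref{e_S} give $\chi(\beta_cJ_L)\le2S(r)\lesssim L^\alpha$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t_poly}}

Fix $\beta\le\beta_c$ and $\Lambda$, and abbreviate $\chi_\Lambda=\chi_\Lambda(\beta J)$. For $n\ge0$ put
\[
\tau_n=\beta|J-J_{2^n}|_1,\qquad T_n=\beta J_{2^n}-\tau_n\delta_0 .
\]
By \eqref{e_upper}, $\tau_n\lesssim2^{-n\alpha}$. By the Griffiths inequality and Lemma~\ref{l_trunc}, $\chi_\Lambda(T_n)\lesssim2^{n\alpha}$.

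Let $N\ge0$ be the smallest integer with $2^{N\alpha}\ge\chi_\Lambda$. Corollary~\ref{c_remove}(a) with $\kappa=\beta(J-J_{2^N})$ gives
\[
R_\Lambda(\beta J)\le e^{2\tau_N\chi_\Lambda}R_\Lambda(T_N)\le e^CR_\Lambda(T_N).
\]

For $n\ge1$ take $\kappa=\beta(J_{2^n}-J_{2^{n-1}})$. Then $|\kappa|_1=\tau_{n-1}-\tau_n\lesssim2^{-n\alpha}$ and $T_n-\kappa-|\kappa|_1\delta_0=T_{n-1}$. The same corollary gives
\[
R_\Lambda(T_n)\le e^CR_\Lambda(T_{n-1}).
\]

Finally, $R_\Lambda(T_0)\lesssim1$ by Corollary~\ref{c_remove}(b). Altogether, $R_\Lambda(\beta J)\lesssim e^{CN}$. By the minimality of $N$ and \eqref{e_chi_lower}, we have $2^{N\alpha}\lesssim\chi_\Lambda$. Hence
\[
R_\Lambda(\beta J)\lesssim\chi_\Lambda^p\qquad\text{with }p=\frac{C}{\alpha\log2}.
\]
This proves Theorem~\ref{t_poly}.\qed

\subsection{Proof of Theorem~\ref{t_static}(c)}

By \eqref{e_mf_lower} and \eqref{e_criterion}, we have $\Phi_r(\beta_cJ)\ge1$ for every $r$. So \eqref{e_average} and \eqref{e_upper} give $N\lesssim S(N)N^{1-\alpha}$, that is, $S(N)\gtrsim N^\alpha$. By \eqref{e_S_v}, $\chi_{B_{2N}}(\beta_cJ)\gtrsim N^\alpha$. Monotonicity in the volume and \eqref{e_chi_lower} extend this lower bound to all radii. The upper bound is part (a).

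It remains to bound the two-point function. Write $G^L=G_{\beta_cJ_L}$ and $\Psi(u)=\sum_{|j|>u}G^L(j)$, and let $r$ be as in \eqref{e_radius}. Apply Lemma~\ref{l_known}(iii) to the set $B_r$ and let $\Lambda\uparrow\Z^d$. Only sites $l\in B_{r+L}$ contribute, so
\[
\Psi(u)\le\tfrac12\Psi(u-r-L)\qquad\text{for }u\ge r+L.
\]
Iterating this and using Lemma~\ref{l_trunc}, we get
\begin{equation}\label{e_tail}
\sum_{|j|>u}G^L(j)\lesssim L^\alpha e^{-cu/L}\qquad(u\ge0).
\end{equation}

The kernel $\kappa=\beta_c(J_{2L}-J_L)$ is supported in $B_{2L}$, and $|\kappa|_\infty\lesssim L^{-d-\alpha}$. By \eqref{e_increment},
\[
G^{2L}(i)-G^L(i)\lesssim L^{-d-\alpha}\sum_{k,l:\ |i-k-l|\le2L}G^{2L}(k)G^{2L}(l)\lesssim L^{\alpha-d}e^{-c|i|/L}.
\]
For $|i|<8L$, the last step is Lemma~\ref{l_trunc}. For $|i|\ge8L$, one of $|k|$ and $|l|$ exceeds $|i|/4$, and we also use \eqref{e_tail}.

Moreover $G^1(i)\lesssim e^{-c|i|}$, by Lemma~\ref{l_trunc} and \eqref{e_tail}, and $G^L$ increases pointwise to $G_{\beta_cJ}$. Summing over $L=1,2,4,\dots$ and using $\alpha<d$ gives $G_{\beta_cJ}(i)\lesssim(1+|i|)^{\alpha-d}$.\qed

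\end{document}
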